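# Higher Arithmetic Fundamental Lemmas and $p$-adic Shtukas: the Jacquet–Rallis Case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an arithmetic fundamental lemma for derivatives of every order over every $p$-adic field. It expresses the $r$-th derivative of the Jacquet–Rallis orbital integral of the unit function as an intersection number on the integral moduli space of unitary $p$-adic shtukas with $r$ legs. We construct the $\ell$-adic cycle classes and the degree map needed to state it. The proof is purely local.

**Contents.** 1. Introduction. 2. Framed Bundles and Euler Classes. 3. Affine Jacquet–Rallis Fibers. 4. Shtukas and Special Cycles. 5. The Degree Map. 6. The Proof of the Arithmetic Fundamental Lemma. A. Supplement on the Generic Fiber.

## 1. Introduction

### 1.1. Arithmetic fundamental lemmas of higher order

The relative trace formula approach to the Gan–Gross–Prasad conjecture and to its arithmetic counterpart rests on two identities for one family of orbital integrals $\mathrm{Orb}(s)$. The Jacquet–Rallis fundamental lemma [Yu11, BP21] computes $\mathrm{Orb}(0)$ by counting self-dual lattices. It was extended to spherical Hecke algebras in [Le23, WZ24]. The arithmetic fundamental lemma, conjectured in [Zh12] and proved for odd $p$ in [Zh21, MZ21, ZZ25], computes $\mathrm{Orb}'(0)$ on a Rapoport–Zink space.

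Over function fields, shtukas with several legs account for higher derivatives [YZ17, FYZ24]. Yun [Yu18, §3.5] stated a higher arithmetic fundamental lemma in that setting and outlined a proof. Wang and Zhang [WZ24, §1.1] also propose to study the Taylor expansions of their orbital integrals. Over a $p$-adic field, we know of no geometric interpretation of $\mathrm{Orb}^{(r)}(0)$ for $r\ge2$. Shtukas with several legs do exist there [SW20], but their integral moduli spaces are only v-sheaves, and no global counterpart is known. In this paper we prove the identity on these spaces, for all $r$.

Let $F/\mathbb Q_p$ be a finite extension with residue field of order $q$. Let $E/F$ be the unramified quadratic extension, with quadratic character $\eta$, and let $V$ be a hermitian space of dimension $n\ge 1$. A pair $(g,u)\in \mathrm U(V)\times V$ is *regular semisimple* if $u,gu,\dots,g^{n-1}u$ is a basis. Put $u^*=(\,\cdot\,,u)$ and $\mathrm S_n(F)=\{\gamma\in \mathrm{GL}_n(E):\gamma\bar\gamma=1\}$. The pair *matches* $(\gamma,u_1,u_2)\in \mathrm S_n(F)\times F^n\times(F^n)^\vee$ if some isomorphism $V\cong E^n$ carries $(g,u,u^*)$ to $(\gamma,u_1,u_2)$.

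Let $v_1$ and $v_2$ be the valuations of $\det(\gamma^iu_1)_{0\le i<n}$ and $\det(u_2\gamma^i)_{0\le i<n}$. The normalized orbital integral is
$$\mathrm{Orb}(s)=(-1)^{v_1}q^{(v_1-v_2)s/2}\int_{\mathrm{GL}_n(F)}\mathbf 1(h^{-1}\gamma h,\,h^{-1}u_1,\,u_2h)\,\eta(\det h)\,|\det h|^s\,dh .$$
Here $\mathbf 1$ is the characteristic function of the integral points, and $\mathrm{GL}_n(O_F)$ has volume $1$.

Let $\mathrm{Sht}^r$ be the integral moduli space of unitary shtukas attached to $V$, with $r$ legs of signature $(1,n-1)$, over an algebraically closed perfectoid field $C$ (Definition 4.1.1). Its legs may collide and may lie in characteristic $p$. Its generic fiber has dimension $nr$.

In §4.3 we attach $\ell$-adic classes to points, to the Kudla–Rapoport cycle $\mathcal Z(u)$ (of codimension $r$), and to the fixed locus $\mathrm{Fix}(g)$ (of virtual codimension $(n-1)r$). For legs in general position they are the usual classes (Appendix A). Write $H_b^*$ for cohomology with bounded support (§4.1).

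**Theorem 1.1.1** (The degree map). *There is a unique linear map $\deg\colon H_b^{2nr}(\mathrm{Sht}^r,\mathbb Q_\ell)\to\mathbb Q_\ell$ that sends the class of every $C$-point to $1$.*

The intersection $\mathcal Z(u)\cap \mathrm{Fix}(g)$ is bounded, so we may define
$$\mathrm{Int}_r(g,u)=\deg\big([\mathcal Z(u)]\cup[\mathrm{Fix}(g)]\big).$$

**Theorem 1.1.2** (Higher arithmetic fundamental lemma). *Let $p$ be any prime, and let $(g,u)$ be a regular semisimple pair matching $(\gamma,u_1,u_2)$. Then for every $r\ge0$ and every $\ell\ne p$,*
$$\mathrm{Int}_r(g,u)=\Big(\frac{-2}{\log q}\Big)^{r}\,\frac{d^r}{ds^r}\Big|_{s=0}\mathrm{Orb}(s).$$

**1.1.3. Consequences and scope.** The number $\mathrm{Int}_r(g,u)$ is an integer, independent of $\ell$ and of all auxiliary choices. As $r$ varies, these numbers determine the whole function $\mathrm{Orb}(s)$.

If $(u,u)=1$, then $\mathcal Z(u)$ is the shtuka space of $u^\perp$, and $\mathrm{Orb}(s)$ is an orbital integral for $\mathrm{GL}_{n-1}$ acting on $\mathrm S_n$, as in [WZ24]. So the theorem covers the group version as well as the semi-Lie version.

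For $r=0$ the theorem is the Jacquet–Rallis fundamental lemma. For $r=1$ there are two conjugate signatures, which explains the factor $2$. When $p$ is odd, comparison with [Zh21, MZ21, ZZ25] shows that $\mathrm{Int}_1$ is twice the intersection number defined with coherent sheaves. We do not prove that compatibility directly. We also treat only the unit function, and not the general spherical functions of [LRZ24, WZ24].

### 1.2. Sketch of the proof

We borrow the outline of [YZ17, Yu18]: both sides are written as traces on one cohomology group, and the traces are compared in $(\mathbb Q^2)^{\otimes D}$. Each step needs a substitute for the global curve.

**1.2.1.** The orbital integral counts points of a projective variety $Y$ in the Witt vector affine Grassmannian. Moving a leg over $\mathrm{Spd}\,O_F$ produces operators $e,f$ on $H^*(Y)$. We show that they generate an action of $\mathrm{GL}_2$ in which duality of lattices is the Weyl element. To do so, we deform $(g,u,u^*)$ over a perfectoid base, where the discriminant $\pi^D$ breaks into distinct factors. The smallness theorems of [Yu11, WZ24] are replaced by a dimension count familiar from the variety of triples of [BFN18].

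**1.2.2.** The space $\mathrm{Sht}^r$ is the fixed locus of a Frobenius-twisted correspondence on an infinite-dimensional space of framed bundles. On this space Frobenius is both contracting and compact. Contraction lets us define cycle classes as Euler classes of *approximate* sections. Compactness lets us define the degree by finite-dimensional approximation, in the manner of Leray and Schauder.

**1.2.3.** Finally, we localize the resulting Lefschetz number to $Y$. The use of contraction for this purpose goes back to [Fu97, Va07]. We need a neighborhood with the same cohomology as $Y$. We obtain it by varying the pseudo-uniformizer of $C$, in the spirit of [FS26, §IV.5].

### 1.3. Structure of the paper

In §2 we set up framed bundles and their Euler classes. In §3 we write the derivatives of $\mathrm{Orb}(s)$ as traces. In §4 we define the cycles. Theorem 1.1.1 is proved in §5 and Theorem 1.1.2 in §6. Appendix A compares our classes with the usual ones and is not used in these proofs.

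### 1.4. Notations

- $\pi$, $k$: a uniformizer and the residue field of $F$.
- $\breve F\supset E$: the completed maximal unramified extension, with Frobenius $\sigma$. We put $\breve V=V\otimes_E\breve F$.
- $C$: a completed algebraic closure of $\bar k((\varpi))$. We put $\rho=|\varpi|$. All v-sheaves lie over $C$ unless stated otherwise.
- $\mathcal Y=\mathcal Y_S$: the curve $\mathrm{Spa}\,W_{O_F}(R^+)\setminus V([\varpi])$ over $S=\mathrm{Spa}(R,R^+)$, with Frobenius $\varphi$ and radius function $\mathrm{rad}=|\pi|\in[0,1)$.
- $X$: the open disc $\{\mathrm{rad}<\rho\}$ in $\mathrm{Spd}\,O_F\times_k\mathrm{Spd}\,C$.
- $\Lambda$: a finite quotient of $\mathbb Z_\ell$. Tate twists are trivialized.
- $H_Z^*$: v-cohomology with support in $Z$. All our classes are compatible as $\Lambda$ varies. Coefficients $\mathbb Q_\ell$ mean that we take the inverse limit and invert $\ell$. Traces on cohomology are alternating traces.

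We use the six functor formalism of [Sc17]. This includes base change for qcqs maps, continuity along cofiltered limits of spatial diamonds, and comparison with schemes. We also use the following facts.

**(F1)** Vector bundles on $\mathcal Y_S$ satisfy v-descent in $S$ [SW20, §19.5]. Over a geometric point, functions on a closed disc in $\mathcal Y$ form a principal ideal domain. Its maximal ideals are given by untilts, and zeros are counted by Newton polygons [FF18], [FS26, §II.1].

**(F2)** Schubert varieties in the Beilinson–Drinfeld Grassmannian over $\mathrm{Div}^m_{\mathcal Y}$ are proper, representable in spatial diamonds, and of finite transcendence dimension. Over $\mathrm{Div}^1_{\mathcal Y}$, the cell of a dominant coweight $\lambda$ is cohomologically smooth of dimension $\dim\lambda=\sum_{i<j}(\lambda^{(i)}-\lambda^{(j)})$ [FS26, §VI.2]. The Schubert varieties at $\pi=0$ come from perfections of projective varieties [Zhu17, BS17].

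**(F3)** Let $f\colon T\to S$ be a map for which $f_!$ is defined. Suppose given a trace $f_!\Lambda[2]\to\Lambda$, and a class of degree $2$ supported on the diagonal whose trace along each projection is $1$. Then $f$ is cohomologically smooth, with dualizing complex $\Lambda[2]$ [Za23].

## 2. Framed Bundles and Euler Classes

### 2.1. The setup

**2.1.1.** Let $S$ be affinoid perfectoid. Over a geometric point of $S$, the supremum norm on the circle of radius $\tau$ is the Gauss norm $|\sum[a_i]\pi^i|_\tau=\max|a_i|\tau^i$. Write $|\cdot|=|\cdot|_\rho$ and
$$\mathbb D=\{\mathrm{rad}\le\rho\},\qquad \mathbb S=\{\mathrm{rad}=\rho\},\qquad \mathbb E=\{\mathrm{rad}\ge\rho\}.$$

Vectors and matrices carry the maximum norm. We regard norms as functions on $S$, evaluated at the rank one generization of a point, and inequalities are pointwise. Thus the closed subsets below are sub-v-sheaves. A point $x\in X(S)$ is a divisor on $\mathbb D$, cut out v-locally by $\xi_x=\pi-[a]$ with $|a|=\mathrm{rad}\,x<\rho$.

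**2.1.2.** For $f\in\mathcal O(\mathbb S)$, let $\|f\|$ be its distance to $\mathcal O(\mathbb D)$ in each geometric fiber. For a finite sum $f=\sum[a_i]\pi^i$ we have $\|f\|=\max_{i<0}|a_i|\rho^i$, because adding a Witt vector does not alter the $a_i$ with $i<0$.

Finite sums are dense. Hence $\|f\|$ is continuous on $S$, and it vanishes identically only if $f\in\mathcal O(\mathbb D)$. Writing $f$ as a rapidly convergent series of finite sums shows that, if $\|f\|<\varepsilon$, then
$$f=f_++f_-,\qquad f_+\in\mathcal O(\mathbb D),\quad f_-\in\mathcal O(\mathbb E),\quad |f_-|_\tau<\varepsilon\rho/\tau\ \text{ for }\tau\ge\rho. \tag{2.1}$$

### 2.2. Framed bundles

**2.2.1.** A *framed bundle* is a vector bundle $\mathcal F$ on $\mathcal Y$ trivialized over $\mathbb E$. Equivalently, it is a bundle on $\mathbb D$ trivialized over $\mathbb S$. If its rank is $n$, we regard $\mathcal F(\mathbb D)$ as a submodule of $\mathcal O(\mathbb S)^n$.

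The *degree* of $\mathcal F$ is minus the winding number along $\mathbb S$ of the determinant of a basis. So the colength of an inclusion is the difference of the degrees. An *elementary modification* at $x\in X$ is an inclusion whose cokernel is a line bundle on $x$.

For $v\in\mathcal O(\mathbb S)^n$, let $\|v\|_{\mathcal F}$ be the fiberwise distance from $v$ to $\mathcal F(\mathbb D)$. Its analogue at radius $\tau$ is $\|v\|_{\mathcal F,\tau}$. For $M\ge0$ put
$$\nu_M(\mathcal F)=\rho^{-M}\,\|\pi^M\|_{\mathcal Hom(\mathcal O^n,\mathcal F)}\le1 .$$
This is non-increasing in $M$. It tends to $0$, because $\mathcal O(\mathbb D)[1/\pi]$ is dense in $\mathcal O(\mathbb S)$.

We say that $\mathcal F$ has *type $c$* if v-locally, and also over every geometric point, it has a basis on $\mathcal Y$ whose matrix $G$ satisfies $|G^{\pm1}|_\tau\le(\tau/\rho)^c$ for $\tau\ge\rho$. Types are preserved by duals and add under tensor products.

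**Lemma 2.2.2.**

1. *If $\nu_M(\mathcal F)<1$, then $\mathcal F$ has a type $c$ depending only on $M$, its rank and its degree. Moreover, $\det\mathcal F$ has v-locally a basis $\pi^{-\deg\mathcal F}(1+w)$ with $|w|_\tau<\rho/\tau$. An elementary modification raises the type by at most $1$.*
2. *The function $\|v\|_{\mathcal F}$ is continuous, and vanishes identically if and only if $v\in\mathcal F(\mathbb D)$. If $\|v\|_{\mathcal F}<\varepsilon$, then v-locally there is $s\in\mathcal F(\mathbb D)$ with $|v-s|<\varepsilon$.*
3. *If in addition $\mathcal F$ has type $c$ and $v$ extends to $\mathbb E$, we can take $s\in\mathcal F(\mathcal Y)$ with $|v-s|_\tau<(\tau/\rho)^c\varepsilon$ for all $\tau\ge\rho$. In particular, $\|v\|_{\mathcal F,\tau}\le(\tau/\rho)^c\|v\|_{\mathcal F}$.*

*Over a geometric point no cover is needed.*

*Proof.* Suppose first that we are given a matrix $\gamma$ over $\mathbb S$ with $|\gamma-1|<1$ and $\pi^M\gamma\mathcal O^n\subset\mathcal F$. By density, such a matrix exists for large $M$.

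Split $\gamma-1=w_++w_-$ by (2.1). Replacing $\gamma$ by $(1+w_-)^{-1}\gamma(1+w_+)^{-1}$ squares the bound on the error. Iterating, we get $\gamma=\gamma_-\gamma_+$ with $\gamma_+$ invertible on $\mathbb D$ and $|\gamma_--1|_\tau<\rho/\tau$ on $\mathbb E$. Thus $\mathcal L=(\pi/[\varpi])^M\gamma_-\mathcal O^n\subset\mathcal F$ has type $M$.

If $\deg\mathcal L<\deg\mathcal F$, consider pairs consisting of $x\in X$ and a line in $\ker(\mathcal L|_x\to\mathcal F|_x)$. They form a proper cover of $S$. Over this cover we can enlarge $\mathcal L$ inside $\mathcal F$ by an elementary modification. Locally, this multiplies the basis by an element of $\mathrm{GL}_n(W_{O_F}(R^+))$ and by $\mathrm{diag}([\varpi]/\xi_x,1,\dots,1)$.

We reach $\mathcal F$ after $\deg\mathcal F+nM$ steps. Since $\xi_x=\pi(1-[a]/\pi)$ with $|a|<\rho$, the resulting basis $G$ has the properties in (1).

In particular, $G$ is an isometry on $\mathbb S$, so $\|v\|_{\mathcal F}=\|G^{-1}v\|$. Now (2) follows from 2.1.2. By (2), the condition $\nu_M<1$ provides $\gamma$ v-locally, which proves (1). For (3), split $G^{-1}v=f_++f_-$ and glue $Gf_+$ to $v-Gf_-$. ∎

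**2.2.3.** For framed bundles of the same rank and degree, put $\mathrm{dist}(\mathcal E,\mathcal E')=\|1\|_{\mathcal Hom(\mathcal E,\mathcal E')}$. An inclusion of colength zero is an equality. So for $\varepsilon\le1$, the distance is less than $\varepsilon$ exactly when, v-locally, $\mathcal E'=\gamma\mathcal E$ with $|\gamma-1|<\varepsilon$.

Hence $\mathrm{dist}$ is an ultrametric. If $\mathcal F(\mathcal E)$ is a tensor construction and $v$ is constant, then
$$\|v\|_{\mathcal F(\mathcal E')}\le\max\big(\|v\|_{\mathcal F(\mathcal E)},\ |v|\,\mathrm{dist}(\mathcal E,\mathcal E')\big).\tag{2.2}$$

### 2.3. Acyclic maps

Call a map $f\colon T'\to T$ of small v-sheaves *acyclic* if $\Lambda\cong Rf_*\Lambda$ on the v-site. This condition is v-local on $T$ and stable under base change. An acyclic map induces isomorphisms on cohomology with support in any closed subset of $T$ and its preimage. The closed unit ball $\mathbb B$ is acyclic over $C$, so $\mathbb B$-homotopic maps of pairs agree on cohomology.

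**Lemma 2.3.1.** *Let $T'\to T$ classify sections $s$ of a vector bundle on $\mathcal Y$, $\mathbb D$, $\mathbb S$ or a divisor, subject to affine-linear equations and to conditions that $s$ lie in given balls for the norms above. If $T'\to T$ has sections v-locally, then it is acyclic.*

*Proof.* Given a section $s_0$, the map $(s,z)\mapsto s_0+[z](s-s_0)$, for $z\in\mathbb B$, contracts $T'$ over $T$. ∎

### 2.4. Orientations

From now on, *smooth* means cohomologically smooth and oriented. We write $\int$ for the trace along a smooth map, applied to classes with proper support.

A vector bundle on a divisor $x\in X(S)$ has a Thom class, and its projectivization is smooth over $S$. So a section has an Euler class supported on its zero locus. We often multiply a class supported on a closed subset by a class defined only on that subset.

**Lemma 2.4.1.** *The disc $X$ is smooth of dimension $1$. The class of its diagonal is the Euler class of the canonical section of $\mathcal O(x)|_y$.*

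*Proof.* Let $F_\infty$ be the completion of a totally ramified $\mathbb Z_p$-extension of $\breve F$. Its tilt is $\bar k((z^{1/p^\infty}))$, and we may arrange that $\pi/z^\sharp$ is a unit. Base change to $O_{F_\infty}$ gives a proper surjection $X'\to X$ from the perfectoid disc $X'=\{|z|<\rho\}$. Define a trace as the composite $R\Gamma_c(X)\to R\Gamma_c(X')\to\Lambda[-2]$.

By (F3), it suffices to check that the Euler class has trace $1$ along both projections. Since $X$ is connected, we check this over the point $\pi=0$. The two slices of the section pull back to $X'$ as $z^\sharp$ and $z$, up to units. These have the same Kummer class, whose boundary has trace $1$. ∎

**2.4.2.** Over a geometric point, consider a section of a rank $n$ bundle on a $\mathbb P^{n-1}$-bundle over $\mathrm{Spec}\,\mathcal O(\mathbb D)$. A reduced isolated zero lying over $x\in X$ contributes $1$ to the integral of the Euler class. Indeed, in a suitable local trivialization the section is $(\xi_x,z_1,\dots,z_{n-1})$, where the $z_i$ are affine coordinates.

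### 2.5. Euler classes of approximate sections

Let $\mathcal F,\mathcal F'$ be framed bundles over $S$ such that $\mathcal N=(\mathcal F+\mathcal F')/\mathcal F$ is a bundle of rank $m$ on a divisor $x\in X(S)$. Let $v$ be a section over $\mathbb S$. Define open subsets
$$U=\{\|v\|_{\mathcal F'}<\|v\|_{\mathcal F}\}\subset S,\qquad \widetilde U=\{w\in\mathcal N|_U:\ \|v-w\|_{\mathcal F}<\|v\|_{\mathcal F}\}.$$

The set $\widetilde U$ misses the zero section. Approximating $v$ by sections of $\mathcal F'$ gives v-local sections of $\widetilde U\to U$, so this map is acyclic.

**Definition 2.5.1.** The class $\mathrm{eu}(v;\mathcal F,\mathcal F')$ is the image of the Thom class under
$$H^{2m}(\mathcal N,\mathcal N\setminus0)\longrightarrow H^{2m}(\mathcal N,\widetilde U)\cong H^{2m}(S,U).$$

This class commutes with base change and is supported on $\{\|v\|_{\mathcal F}\le\|v\|_{\mathcal F'}\}$. If $v\in\mathcal F'(\mathbb D)$, then its image $\bar v\in\mathcal N$ is a section of $\widetilde U$ over $U=\{\bar v\ne0\}$. In that case we recover the Euler class of $\bar v$.

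## 3. Affine Jacquet–Rallis Fibers

In this section we express the right-hand side of Theorem 1.1.2 as a trace.

### 3.1. Orbital integrals

Identify $V$ with $E^n$ by the matching. Let $Y$ be the space of lattices $L\subset\breve V$ with $gL=L$, $u\in L$ and $u^*\in L^\vee$. It is non-empty exactly when the characteristic polynomial of $g$ and the numbers $u^*g^iu$ are integral. We assume this until §6.2.

Let $L_0$ be the lattice spanned by the $g^iu$, and define a symmetric bilinear form by $\langle g^iu,g^ju\rangle=u^*g^{i+j}u$. Then $Y$ consists of the $g$-stable lattices between $L_0$ and its dual. The colength of $L_0$ in its dual is $D=v_1+v_2$. By (F2), $Y$ is the perfection of a projective scheme.

Write $Y=\coprod_{d=0}^DY_d$, where $d$ is the length of $L/L_0$. Duality for $\langle\,,\rangle$ is an involution $\theta$ of $Y$. The Frobenius $\Phi$ of $\breve F^n$ fixes $u$ and $u^*$ and carries $g$ to $g^{-1}$, so it defines each $Y_d$ over $k$. Unfolding the integral gives
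$$\mathrm{Orb}(s)=\sum_{d=0}^D(-1)^dq^{(d-D/2)s}\,\#Y_d(k).\tag{3.1}$$

The $\sigma$-sesquilinear extension of the hermitian form is $\langle v,\Phi w\rangle$, as one checks on the vectors $g^iu$. Hence hermitian duality acts on $Y$ by $\theta\Phi$.

### 3.2. Hecke operators

**3.2.1.** Put $\mathcal F(\mathcal E)=\mathcal End(\mathcal E)\oplus\mathcal E\oplus\mathcal E^\vee$. Let $\mathcal E$ be a rank $n$ bundle on $\mathbb D$ over a base $S$. Call a section $a=(g,u,u^*)$ of $\mathcal F(\mathcal E)$ *admissible* if
$$\mathrm{Disc}(a)=\det(u^*g^{i+j}u)_{0\le i,j<n}$$
is invertible on $\mathbb S$ and has $D$ zeros in each fiber.

As above, $a$ defines a bundle $\mathcal L_a$ spanned by the $g^iu$, together with a symmetric form. Let $p_a\colon Y_a\to S$ classify the $g$-stable bundles $\mathcal E'$ between $\mathcal L_a$ and its dual. These are the modifications of $\mathcal E$ for which $a$ is a section of $\mathcal F(\mathcal E')$. By (F2), $p_a$ is proper.

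The complex $Rp_{a*}\Lambda$ carries the involution $\theta$ and the projectors $1_d$. For the constant section $a_0$ given by our pair, $Y_{a_0}$ is the diamond of $Y$ over $C$. We denote it again by $Y$.

**3.2.2.** Elementary modifications $\mathcal E''\subset\mathcal E'$ at a variable point $x\in X$ form a smooth space of relative dimension $n$ over $Y_a$. On it, $a$ gives a section of
$$\mathcal F(\mathcal E')/\big(\mathcal F(\mathcal E')\cap\mathcal F(\mathcal E'')\big)=\mathcal Hom(H,\mathcal E'|_x/H)\oplus\mathcal E'|_x/H,$$
where $H$ is the hyperplane defining $\mathcal E''$. This bundle has rank $n$.

The section vanishes exactly when $\mathcal E''\in Y_a$. In that case $x$ is a zero of $\mathrm{Disc}(a)$, so the zero locus is proper over $Y_a$. Pull back along $\mathcal E''$, multiply by the Euler class, and integrate. This defines an endomorphism $e=e_+$ of $Rp_{a*}\Lambda$. Modifications $\mathcal E''\supset\mathcal E'$ similarly define $f=e_-$. Both commute with base change.

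**3.2.3.** Let $\mathbf M=(\mathbb Z^2)^{\otimes D}$ be the module of functions on subsets of $\{1,\dots,D\}$. Let $e$ and $f$ act on it by summing over the removal and the addition of one element. Let $\theta$ act by taking complements, and let $1_d$ project to subsets of size $d$.

**Lemma 3.2.4.** *If $S$ is a geometric point and $\mathrm{Disc}(a)$ has simple zeros, then $R\Gamma(Y_a,\Lambda)=\mathbf M\otimes\Lambda$, compatibly with $e,f,\theta,1_d$.*

*Proof.* A point $\mathcal E'$ is determined by the support of $\mathcal E'/\mathcal L_a$, which is an arbitrary subset of the zeros. Duality takes complements. The zero scheme of the section defining $e$ is contained in $\mathbb P(\mathcal E'/\mathcal L_a)$, which is finite and reduced. By 2.4.2, each zero contributes $1$. The case of $f$ is dual. ∎

### 3.3. Rigidity

**Theorem 3.3.1.** *Let $R$ be a noncommutative polynomial in $e,f,\theta,1_0,\dots,1_D$ with integer coefficients. If $R$ acts by zero on $\mathbf M$, then it acts by zero on $R\Gamma(Y,\Lambda)$.*

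*Proof.* Let $T\to Y$ classify pairs $(\mathcal E,a)$, where $\mathcal E\in Y$ and $a\in\mathcal F(\mathcal E)(\mathbb D)$ satisfies $|a-a_0|<\varepsilon$. For small $\varepsilon$, every such $a$ is admissible. Call a geometric point of $T$ *simple* if $\mathrm{Disc}(a)$ has simple zeros there.

The family $p\colon\mathcal R=Y_a\to T$ has the tautological section $\mathcal E'=\mathcal E$. Composing $R$ with restriction to this section gives
$$\psi\colon Rp_*\Lambda\longrightarrow\Lambda_T .$$
By Lemma 3.2.4, $\psi$ vanishes at simple points. Its pullback along the section $a=a_0$ of $T\to Y$ is adjoint to the action of $R$ on $R\Gamma(Y,\Lambda)$. So it suffices to show that a morphism $\psi$ vanishing at simple points is zero.

*Step 1: a stratification.* The relative position of $\mathcal E$ and $\mathcal E'$ is a multiset $\lambda=(\lambda_i)_{i\in I}$ of nonzero dominant coweights, placed at distinct points $y_i$. Only finitely many $\lambda$ occur. Let $G_\lambda\to Y$ classify all modifications of $\mathcal E$ of this kind. It is smooth of relative dimension
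$$m_\lambda=\sum_i(1+\dim\lambda_i).$$
Let $\mathcal R_\lambda\subset T\times_YG_\lambda$ be the closed locus where $\mathcal E'\in Y_a$.

Consider chains of modifications that are bounded by the $\lambda_i$, take place at zeros of $\mathrm{Disc}(a)$, and end in $\mathcal R$. They form a proper $T$-space. The chains with distinct points and exact positions form an open subspace, which is the preimage of the locus of position $\lambda$. The other chains end at positions that are smaller in the lexicographic order of $(\#I,\sum\dim\lambda_i)$. Consequently the $\mathcal R_\lambda$ are locally closed in $\mathcal R$, and they are the strata of a finite filtration by closed subsets.

*Step 2: the contribution of a stratum.* Let $\mathcal V_\lambda\to G_\lambda$ be the space of sections of $\mathcal F(\mathcal E)/(\mathcal F(\mathcal E)\cap\mathcal F(\mathcal E'))$. Write $|\lambda_i|$ for the sum of the absolute values of the entries of $\lambda_i$. Putting the modification in diagonal form shows that $\mathcal V_\lambda$ is v-locally an iterated extension of
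$$n_\lambda=\sum_i(\dim\lambda_i+|\lambda_i|)$$
affine lines. The term $\dim\lambda_i$ comes from $\mathcal End(\mathcal E)$, and the term $|\lambda_i|$ from $\mathcal E\oplus\mathcal E^\vee$.

The stratum $\mathcal R_\lambda$ is the preimage of the zero section under $a\colon T\times_YG_\lambda\to\mathcal V_\lambda$. By Lemma 2.2.2(2), applied to $\mathcal F(\mathcal E)\cap\mathcal F(\mathcal E')$, the image of this map is an open subsheaf. By Lemma 2.3.1, the map is acyclic onto its image. Let $G_\lambda^\circ$ be the part of the zero section inside the image. Writing $p_\lambda=p|_{\mathcal R_\lambda}$, we obtain
$$\mathrm{Hom}(Rp_{\lambda!}\Lambda,\Lambda_T)=H^{2m_\lambda}_{\mathcal R_\lambda}(T\times_YG_\lambda)=H^{2m_\lambda-2n_\lambda}(G_\lambda^\circ).\tag{3.2}$$

This group is zero unless every $|\lambda_i|=1$. In that case each of its elements is a locally constant function on $G_\lambda^\circ$ times a product of the Euler classes of 3.2.2. At a simple point, these Euler classes have local degree $1$ by the proof of Lemma 3.2.4. So an element of (3.2) that vanishes at simple points is zero, provided that every geometric fiber of $\mathcal R_\lambda\to G_\lambda^\circ$ contains a simple point.

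*Step 3: existence of simple points.* Such a fiber consists of the sections $a$ with $|a-a_0|<\varepsilon$ that satisfy, at each $y_i$, a linear condition of the following form:

$(*)$ $g$ preserves a given hyperplane containing $u$, or a given line killed by $u^*$.

Choose $a$ in the fiber so that $\mathrm{Disc}(a)$ has as many distinct zeros as possible. Suppose that $y$ is a multiple zero. Since $u$ or $u^*$ fails to be cyclic at $y$, some condition $(*)$ holds there. If $y=y_i$, we take the given one.

By the Chinese remainder theorem, there is a section $a'$ that satisfies this same condition at $y$, agrees with $a$ at all $y_i\neq y$, and has discriminant vanishing simply at $y$. Indeed, modulo $\xi_y^2$ and in an adapted basis, take $g$ diagonal with distinct eigenvalues at $y$. Take one of $u,u^*$ to be $(\xi_y,1,\dots,1)$ and the other to be $(1,\dots,1)$.

Put $a_z=a+[z](a'-a)$. Then $\mathrm{Disc}(a_z)\equiv\xi_yP(z^\sharp)\pmod{\xi_y^2}$ for a polynomial $P$ with $P(1)\ne0$. For small $z\ne0$, the section $a_z$ therefore lies in the fiber, and $y$ is a simple zero of its discriminant. The zeros move continuously with $z$, so $\mathrm{Disc}(a_z)$ has more distinct zeros than $\mathrm{Disc}(a)$. This is a contradiction.

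*Step 4: conclusion.* By Steps 2 and 3, $\psi$ vanishes on the open stratum of the filtration. So it factors through restriction to the closed complement. The new morphism still vanishes at simple points, since the fibers of $p$ there are finite sets. By induction along the filtration, $\psi=0$. ∎

### 3.4. The trace identity

**Proposition 3.4.1.** *We have*
$$\mathrm{Tr}\big((e+f)^r(\theta\Phi)^*\mid H^*(Y,\mathbb Q_\ell)\big)=\sum_{d=0}^D(-1)^d(D-2d)^r\,\#Y_d(k).$$

*Proof.* We first check that $\Phi^*$ commutes with $e$ and $f$. The Euler class of the $g$-component in 3.2.2 is the pullback along $(g,1)$ of the diagonal class of a projective bundle. It is therefore unchanged when $g$ is replaced by $g^{-1}$.

The remaining ingredients of $e$ and $f$ are defined over $k$, and their total Tate twist is zero. They do not depend on $\rho$, because the zero loci lie over $\pi=0$. So $e$ and $f$ commute with the action of the $q$-Frobenius automorphism of $C$, which is inverse to $\Phi^*$.

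The operators $e,f$ act on $\mathbf M_{\mathbb Q}=(\mathbb Q^2)^{\otimes D}$ as the standard generators of $\mathfrak{sl}_2$. By Schur–Weyl duality, the algebra they generate contains $w^{\otimes D}$ for every $w\in\mathrm{GL}_2(\mathbb Q)$. In particular it contains $\theta$ and all $1_d$. By Theorem 3.3.1, this algebra acts on $H^*(Y,\mathbb Q_\ell)$, and the action commutes with $\Phi^*$.

The matrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ acts as $e+f$ through the Lie algebra, and as $\theta$ through the group. It is conjugate to $\mathrm{diag}(1,-1)$. Hence $(e+f)^r\theta$ is conjugate in this algebra to $\sum_d(D-2d)^r(-1)^d1_d$. The Grothendieck–Lefschetz formula finishes the proof. ∎

## 4. Shtukas and Special Cycles

### 4.1. The moduli spaces

Fix a basis of $V$. Let $\mathcal G$ be the v-sheaf of framed bundles of rank $n$, where the trivial bundle is identified with $\breve V\otimes\mathcal O$. The hermitian form gives $\sigma^*\breve V^\vee\cong\breve V$. Pullback by $\varphi$ turns a framing on $\{\mathrm{rad}\ge\rho\}$ into one on $\{\mathrm{rad}\ge\rho^q\}$. We therefore get a $\mathrm U(V)$-equivariant map
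$$K\colon\mathcal G\to\mathcal G,\qquad K\mathcal E=\varphi^*\mathcal E^\vee .$$

It restricts to $\theta\Phi$ on $Y$, and $\deg K\mathcal E+\deg\mathcal E$ is constant. For $h\in\mathrm{GL}_n(\mathcal O(\mathbb E))$ we have $K(h\mathcal E)=K(h)K\mathcal E$, where $K(h)$ is the conjugate of ${}^t\varphi(h)^{-1}$ by a constant matrix.

**Definition 4.1.1.** For $\mu\in\{+,-\}^r$, let $\mathrm{Hk}^\mu$ classify legs $x_1,\dots,x_r\in X$ and bundles $\mathcal E_0,\dots,\mathcal E_r\in\mathcal G$ such that:

- $\mathcal E_{i-1}\subset\mathcal E_i$ (if $\mu_i=+$) or $\mathcal E_{i-1}\supset\mathcal E_i$ (if $\mu_i=-$) is an elementary modification at $x_i$;
- $\deg\mathcal E_r=\deg K\mathcal E_0$.

Let $\mathrm{Sht}^\mu\subset\mathrm{Hk}^\mu$ be the locus $\mathcal E_r=K\mathcal E_0$, and put $\mathrm{Sht}^r=\coprod_\mu\mathrm{Sht}^\mu$.

Over $\bar k$, a torsor under the unramified unitary group is a vector bundle, and $K$ is its Frobenius pullback. So this definition combines the several legs of [SW20, Lecture 23] with the integral models of [SW20, Lecture 25]. The signs $\mu$ index the components of $(\mathrm{Spd}\,O_E)^r\times\mathrm{Spd}\,C$, with products taken over $k$. Restricting the legs to $X$ loses nothing, since our intersection lies over $\pi=0$.

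The space is empty unless $r\equiv\mathrm{val}\det V\pmod 2$. In that case $\mu$ determines $j=\deg\mathcal E_r$. We now fix $\mu$ and drop it from the notation. The map $\mathcal E_r\colon\mathrm{Hk}\to\mathcal G^j$ to the degree $j$ part of $\mathcal G$ is smooth of relative dimension $nr$.

**4.1.2.** For $0<t<1$, let $Z_{M,t}\subset\mathrm{Hk}$ be defined by
$$\nu_M(\mathcal E_0)\le t,\qquad \mathrm{rad}\,x_i\le t\rho\quad(1\le i\le r).$$
Let $O_{M,t}$ be defined by the corresponding strict inequalities. The $Z_{M,t}$ form a directed family, and every quasi-compact subset lies in one of them. Their subsets are called *bounded*. We put
$$H_b^*(\mathrm{Sht},\mathbb Q_\ell)=\varinjlim_{M,t} H^*_{Z_{M,t}}(\mathrm{Sht},\mathbb Q_\ell).$$

### 4.2. Contraction and compactness

**Lemma 4.2.1.** *Fix $M$ and a degree. There is a constant $A$ such that, for $\mathcal E,\mathcal E'$ of this degree with $\nu_M<1$:*

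1. $\mathrm{dist}(K\mathcal E,K\mathcal E')\le A\,\mathrm{dist}(\mathcal E,\mathcal E')^q$;
2. $\|v\|_{\mathcal F(K\mathcal E)}\le A\,\|v\|^q_{\mathcal F(\mathcal E)}$ *for* $v=(0,u,u^*)$ *and for* $v=(g,0,0)$;
3. $\nu_N(K\mathcal E)\le A\rho^{(q-1)N}$ *for all* $N$.

*Proof.* If $\mathcal F$ has type $c$ and $v$ is constant, Lemma 2.2.2(3) gives
$$\|\varphi^*v\|_{\varphi^*\mathcal F}=\|v\|^q_{\mathcal F,\rho^{1/q}}\le\rho^{-qc}\|v\|_{\mathcal F}^q .$$
Apply this to $v=1$, to $(u,u^*)$, to $g^{-1}$ and to $\pi^N$. The Gram matrix changes norms by a bounded factor.

It remains to bound $\|g^{-1}\|$ by a constant times $\|g\|$, and we may assume that $\|g\|$ is small. An endomorphism of $\mathcal E$ close to $g$ has determinant without zeros in $\mathbb D$. So it is invertible, and its inverse is correspondingly close to $g^{-1}$. ∎

### 4.3. Cycle classes

**4.3.1.** Consider the following two chains of framed bundles, each with a constant section:

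- on $\mathrm{Hk}$, the bundles $\mathcal F_i=\mathcal E_i\oplus\mathcal E_i^\vee$ with $v=(u,u^*)$;
- on $\mathrm{Hk}\times_{X^r}\mathrm{Hk}$, the bundles $\mathcal F_i=\mathcal Hom(\mathcal E_i,\mathcal E_i')$ with $v=1$.

The bundle $\mathcal N_i=(\mathcal F_{i-1}+\mathcal F_i)/\mathcal F_{i-1}$ on $x_i$ has rank $1$ in the first case and $n-1$ in the second. The class
$$\prod_{i=1}^r\mathrm{eu}(v;\mathcal F_{i-1},\mathcal F_i)\tag{4.1}$$
is supported where $\|v\|_{\mathcal F_0}\le\dots\le\|v\|_{\mathcal F_r}$.

On shtukas, Lemma 4.2.1 also gives $\|v\|_{\mathcal F_r}\le A\|v\|_{\mathcal F_0}^q$ locally. So on the support these norms are either all zero or locally bounded away from zero. The locus where $v$ is a section of every $\mathcal F_i$ is thus open and closed in the support. In the first case this locus is, by definition, the *Kudla–Rapoport cycle* $\mathcal Z(u)$. In the second it is the diagonal of $\mathrm{Sht}\times_{X^r}\mathrm{Sht}$.

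**Definition 4.3.2.** The classes $[\mathcal Z(u)]$ and $[\Delta_{/X^r}]$ are the components of (4.1) on these loci. From them we define:

- $[\mathrm{Fix}(g)]$, the pullback of $[\Delta_{/X^r}]$ along $z\mapsto(gz,z)$;
- $[\Delta]\in H^{2nr}_\Delta(\mathrm{Sht}\times\mathrm{Sht})$, the product of $[\Delta_{/X^r}]$ with the diagonal class of $X^r$;
- $[z]$, the restriction of $[\Delta]$ to $z\times\mathrm{Sht}$, for $z\in\mathrm{Sht}(C)$.

**4.3.3.** Put $\nu(\mathcal E)=\|(g,u,u^*)\|_{\mathcal F(\mathcal E)}$, so that $Y=\{\nu=0\}$. The next lemma shows in particular that $\mathcal Z(u)\cap\mathrm{Fix}(g)$ is bounded.

**Lemma 4.3.4.** *There are $M_0$ and $c_0$, independent of $\rho$, such that $\nu_{M_0}\le\rho^{-c_0}\nu$. Moreover, every elementary modification $\mathcal E\subset\mathcal E'$ at $x$ satisfies*
$$(\mathrm{rad}\,x)^D\le\rho^{-c_0}\max(\nu(\mathcal E),\nu(\mathcal E')).$$

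*Proof.* We may assume that the values of $\nu$ are less than $1$. Constant matrices have norms that are fixed powers of $\rho$. Hence approximations of $g$ and $u$ give a map $\mathcal O^n\to\mathcal E$ that approximates the matrix $G_1=(g^iu)_i$, with the loss of such a factor. Choose $M_0$ with $\pi^{M_0}G_1^{-1}$ integral. This proves the first claim.

Similarly, $(u^*g^i)_i$ is approximated by a map $\mathcal E'\to\mathcal O^n$. The determinant of $\mathcal O^n\to\mathcal E\to\mathcal E'\to\mathcal O^n$ vanishes at $x$. It approximates $\mathrm{Disc}(a_0)=\pi^D\cdot\text{unit}$ on $\mathbb S$, hence on $\mathbb D$. Now evaluate at $x$. ∎

## 5. The Degree Map

### 5.1. Finite-dimensional approximation

Fix $Z=Z_{M,t}$. Put $\mathrm{Hk}'=\{\nu_M(\mathcal E_0)<1\}$, and define the open subset
$$\mathrm{Sht}^\varepsilon=\{\mathrm{dist}(\mathcal E_r,K\mathcal E_0)<\varepsilon\}\subset\mathrm{Hk}'.$$
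We first correct an approximate shtuka to a true one. The successive approximation used here is familiar from equal characteristic (cf. [HV11]).

**Lemma 5.1.1.** *There is $A_1\ge1$ with the following property. For small $\varepsilon$, there are an acyclic map $P\to\mathrm{Sht}^\varepsilon$ and a matrix $h$ on $\mathbb E$ over $P$ such that $|h-1|\le A_1\varepsilon$ and $h\mathcal E_\bullet$ is a shtuka.*

*Proof.* By Lemmas 2.2.2(1) and 4.2.1(3), the bundle $\mathcal Hom(\mathcal E_r,K\mathcal E_0)$ has a fixed type $c$ on $\mathrm{Hk}'$. Put $A_1=\rho^{-c}$. Let $P$ classify maps $\gamma\colon\mathcal E_r\to K\mathcal E_0$ on $\mathcal Y$ with $|\gamma-1|_\tau\le A_1\varepsilon$ for all $\tau\ge\rho$. It is acyclic over $\mathrm{Sht}^\varepsilon$ by Lemmas 2.2.2(3) and 2.3.1. Since the degrees agree, $\gamma\mathcal E_r=K\mathcal E_0$.

For the supremum norm on $\mathbb E$, we have $|K(\gamma)-1|=O(|\gamma-1|^q)$. So the product $h=\cdots K^2(\gamma)K(\gamma)\gamma$ converges and satisfies $h=K(h)\gamma$. Therefore $h\mathcal E_r=K(h)K\mathcal E_0=K(h\mathcal E_0)$. ∎

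**5.1.2.** Assume $A_1\varepsilon<t$. By (2.2), changing the framing by $h$ preserves $Z_{M,t'}$ and $O_{M,t'}$ for all $t'\ge t$. Pulling back to $P$ thus defines a map
$$H_Z^*(\mathrm{Sht})\to H_Z^*(\mathrm{Sht}^\varepsilon),\qquad\beta\mapsto\beta^\varepsilon .$$
This construction is multiplicative. It also applies on $O_{M,t'}$, and after taking the product with any v-sheaf.

The homotopy $1+[z](h-1)$ stays inside $\mathrm{Sht}^{2A_1\varepsilon}$, by Lemma 4.2.1(1). Hence
$$(\alpha|_{\mathrm{Sht}})^\varepsilon=\alpha|_{\mathrm{Sht}^\varepsilon}\qquad\text{for }\alpha\in H_Z^*(\mathrm{Sht}^{2A_1\varepsilon}).\tag{5.1}$$

**5.1.3.** By Lemma 4.2.1(3), we can choose $N$ so large that $\nu_N(K\mathcal E_0)<\varepsilon/2$ on $\mathrm{Hk}'$ and $m=j+nN\ge1$. Let $Q\subset\mathcal G^j$ be the locus of bundles containing $\pi^N\mathcal O^n$. By (F2), it is proper over the $m$-th symmetric power of $X$.

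Let $\widetilde Q\to Q$ classify flags of elementary modifications
$$\pi^N\mathcal O^n=\mathcal L_0\subset\mathcal L_1\subset\dots\subset\mathcal L_m=\mathcal L$$
at points $y_1,\dots,y_m\in X$. This map is proper and surjective, and $\widetilde Q$ is connected and smooth of dimension $nm$. Put $\mathrm{rad}\,\mathcal L=\max_i\mathrm{rad}\,y_i$.

For $\mathcal E\in Q$ containing $\mathcal L_{i-1}$, the condition $\mathcal L_i\subset\mathcal E$ is the vanishing of the map
$$\ker(\mathcal L_{i-1}|_{y_i}\to\mathcal L_i|_{y_i})\longrightarrow\mathcal E|_{y_i}.$$
This map is a section of a bundle of rank $n$. The product of the successive Euler classes is a class $\kappa_0$ on $Q\times\widetilde Q$, of degree $2nm$, supported on $\{\mathcal E=\mathcal L\}$. We have
$$\int_{\widetilde Q}\kappa_0=m!\ \in H^0(Q).\tag{5.2}$$
Indeed, $Q$ is connected, so we may compute where $\mathcal E/\mathcal L_0$ is supported at $m$ distinct points. There we have $m!$ flags, and each contributes $1$ by 2.4.2.

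**5.1.4.** Over $\{\nu_N<\varepsilon/2\}\subset\mathcal G^j$, consider the matrices $\gamma$ with $|\gamma-1|<\varepsilon/2$ and $\pi^N\gamma\mathcal O^n\subset\mathcal E$. They form an acyclic cover, which maps to $Q$ by $\gamma^{-1}\mathcal E$. So the pullback of $\kappa_0$ descends to a class $\kappa$ on $\{\nu_N<\varepsilon/2\}\times\widetilde Q$, supported where $\mathrm{dist}(\mathcal E,\mathcal L)\le\varepsilon/2$. Using the section $\gamma=1$, we see that $\kappa$ restricts to $\kappa_0$ on $Q\times\widetilde Q$.

Let $\kappa^K$ be the pullback of $\kappa$ to $\mathrm{Hk}'\times\widetilde Q$ along $K\mathcal E_0$. If $\varepsilon<\rho$, then on its support
$$\mathrm{rad}\,\mathcal L\le\rho^{1+1/m}.\tag{5.3}$$

To see this, apply $\varphi$ to the basis of $\det\mathcal E_0$ in Lemma 2.2.2(1). It follows that $\det K\mathcal E_0$ has a basis $\pi^{-j}(1+w)$ with $|w|\le\rho^{q-1}\le\rho$. Hence $\det\mathcal L$ has such a basis with $|w|\le\rho$. So the divisor $\sum y_i$ is cut out by a function on $\mathbb D$ within $\rho^{m+1}$ of $\pi^m$. Evaluating at $y_i$ gives (5.3).

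**5.1.5.** Let $\widetilde{\mathrm{Hk}}\subset\mathrm{Hk}'\times\widetilde Q$ be the locus $\mathcal E_r=\mathcal L$. It is open in a tower of projective bundles over $X^{r+m}$, so it is smooth of dimension $nr+nm$. For $\beta\in H_Z^{2nr}(\mathrm{Sht},\mathbb Q_\ell)$, define
$$I(\beta)=\frac1{m!}\int_{\widetilde{\mathrm{Hk}}}\beta^\varepsilon\cup\kappa^K .$$
The integrand has compact support, by (5.3) and the definition of $Z$. We shall see that $I$ does not depend on the choices.

### 5.2. A Lefschetz formula

Let $\nu$ be any continuous non-negative function on $\mathcal G^j$ satisfying $\nu(\mathcal E')\le\max(\nu(\mathcal E),A\,\mathrm{dist}(\mathcal E,\mathcal E'))$ for some constant $A$. Let $\alpha\in H^{2nr}_\Sigma(\mathrm{Hk})$ be a class with closed support $\Sigma$. Assume that there is $\delta>0$ such that
$$\mathcal E_\bullet\in\Sigma,\ \ \nu(\mathcal E_r)\le\delta\quad\Longrightarrow\quad\mathcal E_\bullet\in Z,\ \ \nu(K\mathcal E_0)\le\rho\,\nu(\mathcal E_r).\tag{5.4}$$
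Then $\{\nu(\mathcal E_r)=0\}$ is open and closed in $\Sigma\cap\mathrm{Sht}$. Let $\beta$ be the corresponding component of $\alpha|_{\mathrm{Sht}}$.

Take $\varepsilon$ small in terms of $Z$, $A$ and $\delta$, and choose $N$ as in 5.1.3. Put
$$Y'=\{\nu=0\},\qquad\Omega=\{\nu(\mathcal L)<\delta,\ \mathrm{rad}\,\mathcal L<\rho^{1+1/(2m)}\}\subset\widetilde Q .$$

**Proposition 5.2.1.** *Suppose that $Y'$ is the diamond of a perfect projective scheme. Let $B$ be a sub-v-sheaf of $\{\nu\le\delta\}$ containing $Y'$ and the image of $\Omega$. Suppose that $R\Gamma(B\times S)\cong R\Gamma(Y'\times S)$ for all $S$. Then $m!\,I(\beta)$ is the trace of the operator*
$$H^*(Y')\cong H^*(B)\longrightarrow H^*(Y'),\qquad\omega\longmapsto\int\alpha\cup\kappa^K\cup\omega|_\Omega ,$$
*where the integral is along $\mathcal E_r\colon\mathrm{Hk}|_{Y'}\times\Omega\to Y'$.*

*Proof.* On $\Sigma\cap\mathrm{Sht}^{2A_1\varepsilon}$, the inequality $\nu(\mathcal E_r)\le\delta$ implies
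$$\nu(\mathcal E_r)\le\max(\rho\,\nu(\mathcal E_r),\,2AA_1\varepsilon)<\delta .$$
So it defines an open and closed part of the support, contained in $Z$. By (5.1), $\beta^\varepsilon$ is the corresponding component of $\alpha$.

By (5.4), $\Sigma$ is proper over $\{\nu\le\delta\}$. Integrating $\alpha\cup\kappa^K$ along $\mathcal E_r$ gives a class $\chi$ of degree $2nm$ on $B\times\widetilde Q$. By (5.3) and (5.4), it is supported on $B\times W$, where
$$W=\{\nu(\mathcal L)\le\rho\delta,\ \mathrm{rad}\,\mathcal L\le\rho^{1+1/m}\}$$
is a compact subset of $\Omega$. By Fubini, $m!\,I(\beta)$ is the integral of the pullback of $\chi$ along the graph $\Omega\to B\times\Omega$.

The complex $\mathsf R=R\Gamma(B,\Lambda)=R\Gamma(Y',\Lambda)$ is perfect. By hypothesis and proper base change for $Y'$,
$$R\Gamma_{B\times W}(B\times\Omega)=\mathsf R\otimes^{\mathbb L} R\Gamma_W(\Omega).$$
Cup product and integration give a map $R\Gamma_W(\Omega)[2nm]\to\mathsf R^\vee$. The resulting image of $\chi$ in $\mathsf R\otimes^{\mathbb L}\mathsf R^\vee$ is the stated operator, and its trace is the integral along the graph. Now pass to the limit over $\Lambda$. ∎

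### 5.3. Existence and uniqueness

**Lemma 5.3.1.** *If $\varepsilon$ is small in terms of $Z$, then $I([z])=1$ for every geometric point $z$ of $Z\cap\mathrm{Sht}$. The same holds for the restriction of $[\Delta]$ to $\mathrm{Sht}\times z$.*

*Proof.* Extend $C$ so that $z=(x^0_\bullet,\mathcal E^0_\bullet)$ is rational. Take $\nu=\mathrm{dist}(\mathcal E_r^0,\cdot)$. Let $\alpha$ be the product of the class of the legs $x_\bullet^0$ with (4.1). On its support the legs are $x^0_\bullet$, and $\mathrm{dist}(\mathcal E_0^0,\mathcal E_0)\le\nu(\mathcal E_r)$. By Lemma 4.2.1(1), condition (5.4) holds for some $\delta<1$ depending only on $Z$.

Here $Y'$ is a point. Take $B=\{\nu<\delta\}$. The group $\{|\gamma-1|<\delta\}$ is acyclic both over $C$ and over its orbit $B$, by Lemma 2.3.1. So $B$ is acyclic, and Proposition 5.2.1 applies.

Over $\mathcal E_r=\mathcal E_r^0$, the factors of (4.1) become ordinary Euler classes, successively for $i=r,\dots,1$. Each cuts out a reduced point of $\mathbb P^{n-1}$. So $\alpha$ is supported at $z$ and has integral $1$. The operator is therefore multiplication by $\int_{\widetilde Q}\kappa=m!$. Interchanging the two factors does not affect the argument. ∎

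*Proof of Theorem 1.1.1.* We first show that point classes span $H_b^{2nr}$. Let $\beta$ be supported in $Z=Z_{M,t}$. Choose $t<t_1<t_2<1$, and write $Z_i,O_i$ for the parts of $\mathrm{Sht}$ lying in $Z_{M,t_i},O_{M,t_i}$. We apply the formula for $I$, in the first variable, to the identity
$$\mathrm{pr}_1^*\beta\cup[\Delta]=\mathrm{pr}_2^*\beta\cup[\Delta]$$
on $O_2\times\mathrm{Sht}$. Both sides are supported in $Z\times Z$.

For the right side, we may restrict the second variable to $O_1$. There $[\Delta]$ is supported in $Z_1\times O_1$, and $I([\Delta])=1\in H^0(O_1)$ by Lemma 5.3.1. So the right side yields $\beta$.

For the left side, regard $[\Delta]$ as supported in $O_2\times Z_2$. Let $U\subset\widetilde{\mathrm{Hk}}$ be the preimage of $O_{M,t_2}\cap\mathrm{Sht}^\varepsilon$. We obtain
$$\beta=\frac1{m!}\int_U(\beta^\varepsilon\cup\kappa^K)\cup[\Delta]^\varepsilon\qquad\text{in }H^{2nr}_{Z_2}(\mathrm{Sht},\mathbb Q_\ell).$$

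This integral depends only on the class of $\beta^\varepsilon\cup\kappa^K$ in the top compactly supported cohomology of the smooth space $U$. By Poincaré duality, that group has one generator for each connected component. Only finitely many components meet the support.

Each component contains a $C$-point. Indeed, $U$ is open in a tower of smooth, hence open, maps whose fibers are $X$ or projective spaces, and classical points are dense in these fibers.

Thus $\beta$ is a linear combination of restrictions of $[\Delta]^\varepsilon$ to $C$-points of $U$. Lifting such a point to $P$ identifies the restriction with $[z]$ for $z=h\mathcal E_\bullet$. This proves spanning, and hence uniqueness.

Finally, suppose that $\sum c_i[z_i]=0$ in $H_b^{2nr}$. This relation holds with support in some $Z_{M,t}$. Applying a corresponding functional $I$ gives $\sum c_i=0$. So $\deg$ exists. ∎

The same argument shows that $\deg\beta=I(\beta)$ for all sufficiently small $\varepsilon$ and all $N$ as in 5.1.3.

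## 6. The Proof of the Arithmetic Fundamental Lemma

We now take for $\nu$ the function of 4.3.3, so that $Y'=Y\cap\mathcal G^j$.

### 6.1. Neighborhoods of the affine Jacquet–Rallis fiber

**Lemma 6.1.1.** *There is $b_0$ with the following property. For every integer $b\ge b_0$ and every $N\ge M_0$ with $m\ge 1$, the subset*
$$B=\{\mathcal L\in Q:\ \nu(\mathcal L)\le\rho^b,\ \ \mathrm{rad}\,\mathcal L\le\rho^{1+1/(2m)}\}$$
*satisfies $R\Gamma(B\times S)\cong R\Gamma(Y'\times S)$ for all $S$.*

*Proof.* Both $B$ and $Y'$ are proper spatial diamonds, so it suffices to take $S=\mathrm{Spd}\,C$.

The data $g,u,u^*$ are defined over $\breve F$. So the definition of $B$ makes sense with any pseudo-uniformizer $z$ in place of $\varpi$, with all norms taken at radius $|z|$. The defining inequalities are unchanged when the absolute value is raised to a power. We thus obtain a proper family $B(z)\supset Y'$ over $\mathrm{Spd}\,\bar k((z))$.

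Let $\mathcal L\in B(z)$, with $|z|\le\rho$. If $b>c_0$, Lemma 4.3.4 gives $\nu_{M_0}(\mathcal L)<1$ at radius $|z|$. So at that radius $\mathcal F(\mathcal L)$ has a type $c$ independent of $z$, $b$ and $N$. Lemma 2.2.2(3) then gives, at radius $\rho$,
$$\nu(\mathcal L)\le(\rho/|z|)^c|z|^b .$$
Take $b_0>\max(c,c_0)$. Then $B(z)\subset B$. The same estimate shows that the $B(z)$ decrease as $|z|\to0$, with intersection $Y'$. Hence
$$H^i(Y')=\varinjlim_{|z|\to0}H^i(B(z)).$$

Over an annulus $\{\rho^a\le|z|\le\rho\}$ over $C$, restriction defines a map from the constant sheaf $H^i(B)$ to the sheaf with stalks $H^i(B(z))$. The latter is pulled back from a discrete Galois module of $\bar k((z))$. So both sheaves are filtered unions of finite local systems.

The annulus is connected and quasi-compact, and the map is an isomorphism at $z=\varpi$. It is therefore an isomorphism everywhere. Thus every term of the limit is $H^i(B)$. ∎

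### 6.2. From intersection numbers to orbital integrals

*Proof of Theorem 1.1.2.* Suppose first that the integrality condition of §3.1 fails. Then $\mathrm{Orb}(s)=0$. Also $(g,u,u^*)$ is not a section of any $\mathcal F(\mathcal E)$, since its invariants would then be regular at $\pi=0$. So the intersection is empty, and both sides vanish.

Otherwise, fix $\mu$ with $\mathrm{Hk}^\mu\ne\varnothing$. Let $\alpha$ be the product on $\mathrm{Hk}$ of the first class (4.1) with the pullback of the second along $(g,1)$.

We have $\mathcal Hom(g\mathcal E,\mathcal E)\cong\mathcal End(\mathcal E)$. This isomorphism takes $1$ to $g$ and changes norms by a bounded factor. So on the support of $\alpha$, every $\nu(\mathcal E_i)$ is at most a constant times $\nu(\mathcal E_r)$.

By Lemmas 4.3.4 and 4.2.1(2), condition (5.4) holds with $Z=Z_{M_0,\rho}$ and $\delta=\rho^b$, for $b$ large. The corresponding class $\beta$ is $[\mathcal Z(u)]\cup[\mathrm{Fix}(g)]$. Fix such a $b\ge b_0$, then a small $\varepsilon$, and then a large $N$. By Lemma 6.1.1, Proposition 5.2.1 applies.

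It remains to compute the operator. If $\mathcal E_r\in Y$, the factors of $\alpha$ with index $r$ are ordinary Euler classes, by §2.5. Their product is the class that defines $e_{\mu_r}$, and it is supported where $\mathcal E_{r-1}\in Y$. We continue downward in the same way.

In particular, $K\mathcal E_0\in Y'\subset Q$ on the resulting support, so there $\kappa$ restricts to $\kappa_0$. By (5.2), integration over $\Omega$ turns $\omega$ into $m!\,K^*\omega$. Therefore
$$\deg\beta=\mathrm{Tr}\big(e_{\mu_r}\cdots e_{\mu_1}(\theta\Phi)^*\mid H^*(Y',\mathbb Q_\ell)\big).$$

For degree reasons, this operator has no diagonal block on any other $H^*(Y_d)$. It has none at all if $\mathrm{Hk}^\mu$ is empty. So we may replace $Y'$ by $Y$ and sum over all $\mu$:
$$\mathrm{Int}_r(g,u)=\mathrm{Tr}\big((e+f)^r(\theta\Phi)^*\mid H^*(Y,\mathbb Q_\ell)\big).$$

By Proposition 3.4.1 and (3.1), this equals
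$$\sum_{d=0}^D(-1)^d(D-2d)^r\,\#Y_d(k)=\Big(\frac{-2}{\log q}\Big)^r\mathrm{Orb}^{(r)}(0).\qquad∎$$

## Appendix A. Supplement on the Generic Fiber

### A.1. Comparison with the usual cycle classes

Let $\mathrm{Sht}^\circ$ be the open locus where the legs have positive radius and lie in distinct Frobenius orbits. There the framing extends meromorphically to $\{\mathrm{rad}>0\}$, and it trivializes $\mathcal E_i$ at $x_i$. The modifications define an étale period map $\mathrm{Sht}^\circ\to(\mathbb P^{n-1}_X)^r$ [SW20, Lecture 23].

In both cases of 4.3.1, the section $v$ therefore has an image $w_i\in\mathcal N_i$. The section $w=(w_i)$ is pulled back from a transversal section defining a product of hyperplanes in the first case, and a product of diagonals in the second.

**Proposition A.1.1.** *Over $\mathrm{Sht}^\circ$, each of $\mathcal Z(u)$ and $\Delta_{/X^r}$ is open and closed in the corresponding locus $\{w=0\}$. Its class is the Euler class of $w$ along it.*

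*Proof.* The cycle is closed in $\{w=0\}$, which is smooth of the expected codimension. By purity, we may work near a point of the cycle, with uniform implied constants.

Choose a rational power $\tau$ of $\rho$ with $\tau^{1/q}<\min\mathrm{rad}\,x_i$, such that the circle of radius $\tau$ meets no Frobenius translate of a leg. Then $t=\|v\|_{\mathcal F_i,\tau}$ is independent of $i$. Put $|w_i|=\|w_i\|_{\mathcal F_{i-1}}$ and $|w|=\max|w_i|$. Both $t$ and $|w|$ are small near the cycle.

View $v$ as a meromorphic section of $\mathcal F_i$ between the radii $\tau$ and $\rho$. It has polar part $w_l$ at $x_l$ for each $l>i$. Its other poles lie at finitely many proper Frobenius translates of the legs, with polar parts of size $O(|w|^q)$. (In the diagonal case, Frobenius interchanges the two shtukas. This changes $|w_l|$, the distance between two points of projective space, by a bounded factor.)

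Write $v$ in a basis of the bundle that allows these poles, and split its coordinates by (2.1) at radius $\tau$. Modulo sections of $\mathcal F_i$, the section $v$ is then within $O(t)$ of the sum of its polar parts.

Only proper translates occur inside radius $\tau^{1/q}$. Applying Frobenius to that circle gives $t=O(\max(t,|w|^q)^q)$, so $t=O(|w|^q)$. At radius $\rho$ we conclude that
$$\|v\|_{\mathcal F_i}=O(m_i),\qquad\|v-w_i\|_{\mathcal F_{i-1}}=O(m_i),\qquad\text{where }\ m_i=\max\big(|w|^q,\ \max_{l>i}|w_l|\big).$$
So near our point, the cycle equals $\{w=0\}$.

For a large constant $A$, put $U_i=\{|w_i|>Am_i\}$. Over $U_i$, the section $w_i$ lies in the set $\widetilde U$ of §2.5. Hence $\mathrm{eu}(v;\mathcal F_{i-1},\mathcal F_i)$ and the Euler class of $w_i$ agree in cohomology relative to $U_i$.

Outside $\bigcup U_i$ we have $|w|\le A^r|w|^q$, which forces $w=0$ near the cycle. The two products therefore agree with support in the cycle. ∎
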